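# Quantization of the Hitchin system and Hecke eigenmodules for reductive groups in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bezrukavnikov and Travkin quantized the Hitchin system and constructed the Hecke eigenmodules attached to opers for $GL_n$ in odd characteristic. We extend their theorem to every split reductive group, in an explicit range of characteristics independent of the curve. The quantization theorem and the eigenproperty for all minuscule coweights hold in every odd very good characteristic. For $p$ greater than the Coxeter number we also define the quasi-minuscule Hecke functors and prove the eigenproperty for them.

## 1. Introduction

Let $C$ be a smooth projective geometrically connected curve of genus $g\ge2$ over a field $k$. Fix a square root of its canonical bundle $\omega$. Let $G$ be a split connected reductive group with dual group $\check G$, and let $\mathrm{Bun}=\coprod_{\gamma\in\pi_1(G)}\mathrm{Bun}^\gamma$ be the stack of $G$-bundles on $C$. Let $\mathcal D$ be the module of crystalline differential operators on $\mathrm{Bun}$, twisted by half the canonical class.

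Let $\mathrm{Op}$ be the scheme of marked $\check G$-opers and put $A=\mathcal O(\mathrm{Op})$. For a dominant coweight $\lambda$ of $G$, the Weyl module $V_\lambda$ of $\check G$ and the universal oper give a bundle $\mathcal V_\lambda$ on $\mathrm{Op}\times C$, with a connection along $C$.

### Previous results

* In characteristic zero, Beilinson and Drinfeld [BD] proved that $\Gamma(\mathrm{Bun}^\gamma,\mathcal D)=A$ and that $\mathcal D$ is a family of Hecke eigenmodules over $\mathrm{Op}$. Frenkel and Teleman [FT] computed the higher cohomology.
* Bezrukavnikov and Travkin [BT, Theorem 1] proved both statements for $G=GL_n$ and the standard Hecke functor in every characteristic other than $2$.
* For semisimple $G$ and $p\nmid |W|$, Chen and Zhu [CZ] constructed a generic Langlands equivalence. In [CZ, §1.3] they leave aside the eigenmodules coming from opers, and note that non-minuscule Hecke functors had not been defined in characteristic $p$.
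* On the formal disc, the Feigin–Frenkel theorem holds for classical groups when $p$ exceeds the Coxeter number, and for exceptional groups when $p\gg0$ [ATV]. Dhillon and Losev [DL] treat all types above the Coxeter number, including noncritical levels.

I know of no previous proof of either global statement for general $G$ in positive characteristic.

### The theorem

Call an odd prime $p$ *admissible* if $G$ is related, by central isogenies of degree prime to $p$, to a product of general linear groups and almost simple groups for which $p$ is very good. Every odd very good prime is admissible. For $GL_n$, every odd prime is admissible. Let $h$ be the largest Coxeter number of a simple factor of $G$.

A dominant coweight is *minuscule* if it pairs with every root to $0$ or $\pm1$. It is *quasi-minuscule* if it is the coroot of the highest root of a simple factor. For such $\lambda$, §2.4 defines the cohomology functors $H^i_\lambda$ of the Hecke transform.

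**Theorem.** *Suppose $p=\operatorname{char}k$ is admissible.*

**(a)** *For every $\gamma$ there is a canonical isomorphism of filtered algebras*
$$A\xrightarrow{\ \sim\ }\Gamma(\mathrm{Bun}^\gamma,\mathcal D).$$
*Its associated graded is pullback along the Hitchin map. The module $\mathcal D$ is faithfully flat over $A$.*

**(b)** *Let $\lambda$ be minuscule, or let $\lambda$ be quasi-minuscule and $p>h$. Then $H^i_\lambda(\mathcal D)=0$ for $i\neq0$, and there is an $A$-linear isomorphism of twisted $D$-modules on $\mathrm{Bun}\times C$*
$$H^0_\lambda(\mathcal D)\cong\mathcal D\boxtimes_A\mathcal V_\lambda .$$

**(c)** *For every $\xi\in\mathrm{Op}(k)$, the module $\mathcal F_\xi=\mathcal D\otimes_Ak_\xi$ is nonzero on every component, and its associated graded is the structure sheaf of the global nilpotent cone. For $\lambda$ as in (b), we have $H^0_\lambda(\mathcal F_\xi)\cong\mathcal F_\xi\boxtimes\mathcal V_{\lambda,\xi}$ and $H^i_\lambda(\mathcal F_\xi)=0$ for $i\ne0$.*

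*The isomorphisms in (a) and (b) also hold for every lift of $C$ to a Cohen ring of $k$.*

For $GL_n$ and $\lambda=(1,0,\dots,0)$ this is the theorem of [BT] in positive characteristic. For $E_8$, part (a) holds for $p\ge7$ and part (b) for $p\ge31$.

The quasi-minuscule case is essential, since simply connected groups have no nonzero minuscule coweights. In characteristic zero the two classes of coweights together generate all Hecke functors under composition and direct summands [NP]. We do not define Hecke functors for other coweights in characteristic $p$.

Unlike [BT], we use the characteristic zero theorem as an input and prove that it holds integrally. Part (a) combines a saturation argument with a study of the Hitchin fibration that allows $p$ to divide $|W|$. Part (b) has three steps. A parity theorem shows that the Hecke transform of $\mathcal D$ is an iterated extension of copies of $\mathcal D$. Part (a) forces these extensions to split locally on $C$. Finally, a rigidity argument identifies the resulting lattice in $\mathcal V_\lambda$.

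## 2. Definitions and inputs

Let $R$ be a Cohen ring of $k$, that is, a complete discrete valuation ring with uniformizer $p$ and residue field $k$. Put $K=R[1/p]$. Lift $C$ to $R$. The theta characteristic lifts because $p\ne2$. Subscripts $R,K,k$ indicate the base.

### 2.1. Lie theory

We use the following standard facts for admissible $p$; see [Ja, §§2, 5, 7] and [Ri]. They also hold in characteristic zero.

**(L1)** Over $\mathbb Z_{(p)}$ there is a perfect invariant form on $\mathfrak g$, which we use to identify $\mathfrak g$ with $\mathfrak g^*$. The quotient $\mathfrak c=\mathfrak g/\!/G=\mathfrak t/W$ is an affine space with homogeneous coordinates $P_i$ of degrees $d_i$. Exactly $z=\dim Z(G)$ of these degrees equal $1$. The map $\mathfrak t\to\mathfrak c$ is finite flat.

**(L2)** Over an algebraically closed field, centralizers of elements of $\mathfrak g$ are smooth, and those of semisimple elements are connected. Each fibre of $\mathfrak g\to\mathfrak c$ has finitely many orbits, exactly one of which is regular. The differential of this map is surjective exactly at the regular elements.

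**(L3)** For nilpotent $y$ there is a cocharacter grading $\mathfrak g=\bigoplus\mathfrak g(i)$ with $y\in\mathfrak g(2)$, such that $Z_G(y)$ lies in the parabolic with Lie algebra $\mathfrak g(\ge0)$.

**(L4)** Let $f\in\check{\mathfrak g}$ be the sum of the negative simple root vectors. Over $\mathbb Z_{(p)}$, the map $\operatorname{ad}f$ is injective on $\check{\mathfrak n}$, and $\check{\mathfrak b}=[f,\check{\mathfrak n}]\oplus\mathfrak s$, where $\mathfrak s$ has a basis $s_i$ of heights $d_i-1$. Moreover $f+\mathfrak s\cong\check{\mathfrak t}/W=\mathfrak c$. We choose the $P_i$ to be the coordinates dual to the $s_i$.

The Hitchin base is $\mathbb B=\bigoplus_iH^0(C,\omega^{d_i})$. Its dimension is $\dim\mathrm{Bun}+z$.

### 2.2. D-modules

A twisted $D$-module on $\mathrm{Bun}$ is a compatible system of modules over the rings $D_U$, for smooth charts $U\to\mathrm{Bun}$. Here $D_U$ is the ring of crystalline differential operators twisted by half the class of $\omega_{\mathrm{Bun}}$. As in [BD, §1],
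$$\mathcal D|_U=D_U/D_U\,T_{U/\mathrm{Bun}},\qquad \operatorname{Hom}_D(\mathcal D,N)=\Gamma(\mathrm{Bun},N).$$
Let $\mathrm{Higgs}=T^*\mathrm{Bun}$ be the classical cotangent stack. Let $\mathcal S$ be the direct image of its structure sheaf on $\mathrm{Bun}$.

### 2.3. Opers

We use marked opers as in [BT, Appendix]. A local trivialization of $\omega^{1/2}$ determines a vector field $\partial$. By (L4) and induction on height, every oper has a unique Drinfeld–Sokolov form
$$\partial+f+\sum v_is_i .$$
Give $v_i$ and its derivatives degree $d_i$. Under a change of trivialization, $v_i$ transforms as a section of $\omega^{d_i}$, up to a differential polynomial of smaller degree. For $d_i=1$ the correction vanishes, because $2\rho\in[f,\check{\mathfrak n}]$. For $d_i>1$ we have $H^1(C,\omega^{d_i})=0$.

Solving the gluing conditions degree by degree therefore gives an isomorphism $\mathrm{Op}_R\cong\mathbb B_R$ under which
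$$v_i=b_i+\text{terms of smaller degree},\tag{1}$$
where $(b_i)$ is the universal point of $\mathbb B$. Thus $A$ is filtered with $\operatorname{gr}A=\mathcal O(\mathbb B)$. The Taylor coefficients of the $v_i$ at any section of $C$ generate $A$ as a filtered algebra.

### 2.4. Hecke functors

Put $e=\langle\rho,\lambda\rangle$ and $d=2e$. We shall define a correspondence $q_1,q_2:\mathcal H\to\mathrm{Bun}\times C$ over $C$, with both maps smooth and projective of relative dimension $d$. We shall also define a line bundle $\mathcal L$ with
$$\mathcal L^{2}\cong q_2^*\omega_{\mathrm{Bun}}\otimes q_1^*\omega_{\mathrm{Bun}}^{-1}.\tag{2}$$
For a twisted $D$-module $N$, pulled back to $\mathrm{Bun}\times C$, set
$$\widetilde H^i(N)=R^{d+i}q_{2*}\bigl(\Omega^\bullet_{q_2}\otimes\mathcal L\otimes q_1^*N\bigr).\tag{3}$$
The Gauss–Manin connection makes this a twisted $D$-module. It is computed on charts, so no derived category of $D$-modules on stacks is needed. Write $T_i$ for the relative tangent bundle of $q_i$.

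**Minuscule case.** Let $\mathcal H$ classify modifications $E_1\dashrightarrow E_2$ of type $\lambda$ at a point $x$. Both projections are partial flag bundles. With $\Lambda_i=\mathfrak g_{E_i}$ we have $T_i=\Lambda_i/(\Lambda_1\cap\Lambda_2)$. The invariant form gives a perfect pairing $T_1\otimes T_2\to\mathcal O(x)/\mathcal O=\omega^{-1}$. Hence (2) holds for $\mathcal L=\omega_{q_2}^{-1}\otimes\omega^e$, and
$$\wedge^aT_1\otimes\omega_{q_2}\otimes\mathcal L=\Omega^a_{q_2}\otimes\omega^{e-a}.\tag{4}$$
Put $H^i_\lambda=\widetilde H^i$.

**Quasi-minuscule case, $p>h$.** Write $\lambda=\theta^\vee$. It defines a grading $\mathfrak g=\bigoplus_{j=-2}^2\mathfrak g_j$ with $\mathfrak g_2=\mathfrak g_\theta$, and a parabolic $P$ with Lie algebra $\mathfrak g_{\ge0}$. Put $Y=G/P$, which has dimension $d-1$.

Let $\mathbf P\subset G[[t]]$ be the preimage of $P$. Let $\mathbf Q$ be the parahoric generated by $\mathbf P$ and the root group of $t^{-1}\mathfrak g_2$. Bundles with these level structures at a moving point give maps
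$$\mathrm{Bun}\times C\xleftarrow{\ r\ }\mathrm{Bun}_{\mathbf P}\xrightarrow{\ s\ }\mathrm{Bun}_{\mathbf Q}$$
with fibres $Y$ and $\mathbb P^1$ respectively. Set
$$\mathcal H=\mathrm{Bun}_{\mathbf P}\times_{\mathrm{Bun}_{\mathbf Q}}\mathrm{Bun}_{\mathbf P},$$
with projections $\pi_i$, diagonal $\Delta$, and $q_i=r\pi_i$. This is the global form of the resolution used in [NP]. Its exceptional divisor is $\Delta$.

Write $\mathfrak g_j$ also for the associated bundles on $\mathrm{Bun}_{\mathbf P}$. The relative tangent bundle of $s$ is $\tau=\mathfrak g_2\otimes\omega^{-1}$. The roots of $\mathfrak g_1\oplus\mathfrak g_2$ sum to $e\theta$, so $\omega_r=(\tau\otimes\omega)^e$. Put $\tau_i=\pi_i^*\tau$, so that $\tau_1\tau_2=\mathcal O(2\Delta)$.

Computing the canonical bundle of $\mathrm{Bun}_{\mathbf P}$ through $r$ and through $s$ shows that the right side of (2) is $(\tau_1\tau_2^{-1})^{e+1}$. We take $\mathcal L=(\tau_2^{-1}(\Delta))^{e+1}$. Then
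$$\omega_{q_2}\otimes\mathcal L=\omega^e\bigl((e-1)\Delta\bigr).\tag{5}$$

The residue sequence for forms with logarithmic poles on $\Delta$, and restriction to $\Delta$, give natural maps
$$N\otimes H_{dR}^{d+i-2}(Y)\xrightarrow{\ \mathrm{Gys}\ }\widetilde H^i(N)\xrightarrow{\ \mathrm{res}\ }N\otimes H_{dR}^{d+i}(Y).$$
Their composite is multiplication by $c_1(\tau)$. Define
$$H^i_\lambda=\ker(\mathrm{res})\quad(i\ge0),\qquad H^i_\lambda=\operatorname{coker}(\mathrm{Gys})\quad(i<0).$$

These are natural direct summands of $\widetilde H^i$. Indeed, $H^*_{dR}(Y_R)=H^*(Y(\mathbb C),R)$, since $Y$ is cellular. The cokernels of $c_1(\tau)$ are the even cohomology groups of the minimal nilpotent orbit. By Juteau [Ju], their torsion involves only bad primes and primes dividing the connection index of the subsystem generated by the long simple roots. All these primes are at most $h$. By hard Lefschetz, the composite is therefore split injective for $i\le0$ and split surjective for $i\ge0$.

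In characteristic zero, the decomposition theorem shows that we have removed exactly the summands supported at the singular point of the Schubert variety. So $H^i_\lambda$ is then the cohomology of the usual Hecke functor with kernel $IC_\lambda$.

### 2.5. The characteristic zero theorems

Let $\mathbb V$ be the critical level vacuum module over $\mathbb Z_{(p)}$, so that $\operatorname{gr}\mathbb V=\mathcal O(\mathfrak g^*[[t]])$. A triangular PBW ordering defines the Harish-Chandra projection
$$\mathrm{HC}:\mathbb V\to\operatorname{Sym}(t^{-1}\mathfrak t[t^{-1}])=\mathcal O(\check{\mathfrak t}[[t]]).$$
Let $\mathrm{Op}^{\rm loc}$ be the scheme of opers on the formal disc. Let $\mathrm{Mi}:\check{\mathfrak t}[[t]]\to\mathrm{Op}^{\rm loc}$ be the Miura map $u\mapsto\partial+f+u$. It is defined over $\mathbb Z_{(p)}$ by §2.3.

**(K1)** (Feigin–Frenkel; see [Fr, Ch. 8] and [MRR, §4.1].) For the appropriate PBW ordering there is an isomorphism $\Phi:\mathcal O(\mathrm{Op}^{\rm loc}_{\mathbb Q})\to\mathbb V_{\mathbb Q}^{G[[t]]}$ with $\mathrm{HC}\circ\Phi=\mathrm{Mi}^*$.

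**(K2)** ([BD, §2.8 and Theorem 3.3.2].) The composite of $\Phi$ with localization at a point of $C$ factors through an isomorphism $A_K\cong\Gamma(\mathrm{Bun}^\gamma_K,\mathcal D)$. It does not depend on the point or the coordinate.

**(K3)** ([BD, §5.2].) We have $H^0_\lambda(\mathcal D_K)\cong\mathcal D_K\boxtimes_{A_K}\mathcal V_{\lambda,K}$, compatibly with $A_K$, and the other $H^i_\lambda(\mathcal D_K)$ vanish.

In [BD], (K3) is stated for untwisted modules, using a square root of $\omega_{\mathrm{Bun}}$. The resulting line bundle on $\mathcal H$ is our $\mathcal L$. For minuscule $\lambda$ this is [EFK, Theorem 1.1]. For quasi-minuscule $\lambda$, both are square roots as in (2) that are trivial on the section $\Delta$ of a $\mathbb P^1$-bundle, so they agree.

The sources treat semisimple groups. The reductive case follows by pullback along the étale map $\mathrm{Bun}_G\to\mathrm{Bun}_{G_{\rm ad}}\times\mathrm{Bun}_{G/[G,G]}$, since the torus case is classical (see [FT, §2]). We orient Hecke modifications so that the eigenvalue in (K3) is $\mathcal V_\lambda$ and not its dual.

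## 3. The Hitchin fibration

Propositions 1 and 3 are known in characteristic zero (Laumon, Faltings, Ginzburg; see [BD, §2]). For the generic fibre in large characteristic, compare [Ng]. We give proofs for all admissible primes. Both statements can be checked over an uncountable algebraically closed field.

**Proposition 1.** *The global nilpotent cone has dimension at most $\dim\mathrm{Bun}$.*

*Proof.* Consider nilpotent pairs $(E,\phi)$ whose generic value is conjugate to a fixed $y$. There are finitely many cases. Take the grading in (L3), with parabolic $P_y$.

The scaling-invariant morphism $G/Z_G(y)\to G/P_y$ gives a generic $P_y$-reduction of $E$. It extends over $C$, and $\phi$ becomes a section of $\mathfrak g(\ge2)_E\otimes\omega$. So it suffices to bound the dimension of the stack of $P_y$-bundles with such a section lying generically in $P_y\cdot y$. This stack maps representably to $\mathrm{Higgs}$.

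By (L2) and (L3), $\operatorname{ad}y:\mathfrak g(i)\to\mathfrak g(i+2)$ is injective for $i\le-1$. By duality it is surjective for $i\ge-1$. The deformation complex
$$\mathfrak g(\ge0)_E\longrightarrow\mathfrak g(\ge2)_E\otimes\omega$$
therefore has torsion cokernel, and its $\mathbb H^2$ vanishes. The stack is thus smooth. By Serre duality its dimension is
$$-\chi(\mathfrak g(\ge0)_E)+\chi(\mathfrak g(\ge2)_E\otimes\omega)=\dim\mathrm{Bun}+\chi(\mathfrak g(-1)_E).$$
Finally, $\operatorname{ad}\phi:\mathfrak g(-1)_E\to\mathfrak g(-1)_E^*\otimes\omega$ is generically an isomorphism. Hence $\chi(\mathfrak g(-1)_E)\le-\chi(\mathfrak g(-1)_E)$, so the last term is at most $0$. ∎

**Corollary 2.** *Over $R$, $K$ and $k$ we have $\operatorname{gr}\mathcal D=\mathcal S$. Both $\mathcal S_R$ and $\mathcal D_R$ are $R$-flat. Over either field, $\mathcal S(U)$ is a nonzero graded free $\mathcal O(\mathbb B)$-module for each nonempty affine chart $U$.*

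*Proof.* The central subbundle $\mathfrak z\otimes\mathcal O\subset T_{U/\mathrm{Bun}}$ acts by zero. So $\mathrm{Higgs}$ is locally cut out in $T^*U$ by $\dim U-\dim\mathrm{Bun}-z$ linear equations. Add lifts of the coordinates of $\mathbb B$. We obtain $\dim U$ homogeneous equations whose zero locus, by Proposition 1, has dimension at most $\dim U$ in both fibres over $R$.

These equations therefore form a regular sequence. This gives flatness over $R$ and graded freeness over $\mathcal O(\mathbb B)$.

The Koszul complex of the linear equations is the associated graded of the Chevalley–Eilenberg complex $D_U\otimes\wedge^\bullet(T_{U/\mathrm{Bun}}/\mathfrak z)$. Its exactness gives $\operatorname{gr}\mathcal D=\mathcal S$. ∎

**Proposition 3.** *Over either field, $\mathrm{Higgs}^\gamma$ is integral and $\Gamma(\mathrm{Higgs}^\gamma,\mathcal O)=\mathcal O(\mathbb B)$. In particular, $\mathcal S$ is torsion-free over $\mathcal O_{\mathrm{Bun}}$.*

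*Proof.* Let $b$ be a geometric generic point of $\mathbb B$, and let $X$ be the fibre of $\mathrm{Higgs}^\gamma$ over $b$. We work over the field of definition of $b$.

*Step 1: $X$ is smooth.* For $j\ge1$, the system $|\omega^j|$ is base point free and defines a generically unramified map. So evaluation of sections in $\mathbb B$ is surjective at every point of $C$, and surjective on first jets at all but finitely many points. A dimension count shows that the first jets of $b$ avoid any given locus that lies over the discriminant and has codimension at least two in each jet space $T\mathfrak c$.

Apply this to the union of the images of the differentials of $\mathfrak g\to\mathfrak c$ at irregular elements. By (L2), its fibre over each point of the discriminant is a finite union of proper subspaces. We conclude that every Higgs field in $X$ is everywhere regular. Since $[\mathfrak g^{\rm reg}/G]\to\mathfrak c$ is a gerbe with smooth band and $C$ is a curve, $X$ is smooth.

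The same count shows that the cameral curve of $b$ is smooth, because $\mathfrak t\to\mathfrak c$ has corank one at the generic point of each wall.

*Step 2: a connectedness principle.* Let $Z$ be reduced, connected and projective, with a surjection $x:Z\to C$. Let $E$ be a torsor on $Z$ under $G$ or $PGL_2$, and let $\varphi$ be a section of $\operatorname{ad}E\otimes x^*\omega$. We claim that the scheme $Z'$ of Borel subalgebras containing $\varphi$ is connected and surjects onto $Z$.

The structure sheaf of the cameral cover $Z''\to Z$ is the direct sum of $\mathcal O_Z$ and negative powers of $x^*\omega$. These negative powers have no sections, so $Z''$ is connected. The map $Z'\to Z''$ is proper. Its fibres are Springer fibres for centralizers of semisimple elements, so they are nonempty and connected. The claim follows.

*Step 3: any two points $m,m'\in X$ lie in the image of a connected reduced projective scheme.* We use Higgs bundles with Iwahori structure at a moving point, as in [Yu].

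Over the function field of $C$, the isomorphisms between $m$ and $m'$ form a torsor under a torus. This torsor is trivial because the field is $C_1$. So we may identify $m$ and $m'$ away from points $x_1,\dots,x_n$.

At each $x_i$ choose, for both bundles, Borel subalgebras containing the value of the Higgs field. Write the relative position of the two Iwahori structures as $w_i\varpi_i$. Here $w_i$ is a reduced word in affine simple reflections and $\varpi_i\in\pi_1(G)$ has length zero. Each Iwahori subalgebra in the corresponding minimal gallery contains the intersection of the first and the last. So each contains the Higgs field. Also $\prod\varpi_i=1$, since $m$ and $m'$ lie over the same component of $\mathrm{Bun}$.

Start from the one-point family $\{m\}$. For $i=1,\dots,n$, enlarge the family as follows, always taking reduced parameter schemes.

1. Choose a point $x\in C$ and a Borel subalgebra containing the Higgs field at $x$.
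2. For each letter of $w_i$, choose an Iwahori subalgebra containing the Higgs field that is equal to the current one or adjacent to it of that type.
3. Apply $\varpi_i$ and forget the level structure.

By Step 2 the final parameter scheme is connected and projective. The chosen galleries give a point mapping to $m'$. For a point mapping to $m$, use the same $x$ throughout, keep the Iwahori fixed in operation 2, and in operation 1 choose the Borel subalgebra just forgotten.

*Conclusion.* The stack $X$ is smooth and connected and has only constant functions. By flatness over $\mathbb B$, the stack $\mathrm{Higgs}^\gamma$ is integral and every function on it is a rational function on $\mathbb B$. By faithful flatness, such a function is regular on $\mathbb B$. ∎

## 4. Proof of part (a)

**Lemma 4.** *The map $\Phi$ sends $\mathcal O(\mathrm{Op}^{\rm loc}_{\mathbb Z_{(p)}})$ into $\mathbb V^{G[[t]]}$. It sends the $n$-th Taylor coefficient of $v_i$ to an element of order $d_i$ whose symbol is the $n$-th Taylor coefficient of $P_i$.*

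*Proof.* Over $\mathbb Q$ or $\mathbb F_p$, an invariant function on $\mathfrak g^*[[t]]$ is determined by its restriction to $\mathfrak t^*[[t]]$. Indeed, arcs with regular semisimple constant term are dense, and by Hensel's lemma they are geometrically conjugate into $\mathfrak t^*[[t]]$. Since $\operatorname{gr}\mathrm{HC}$ is this restriction, $\mathrm{HC}$ is injective on invariants and preserves their degrees. (This standard observation is also used in [DL].)

Let $v$ be an integral function on $\mathrm{Op}^{\rm loc}$. Choose $a\ge0$ minimal with $p^a\Phi(v)\in\mathbb V$. This element is invariant, because invariance can be checked over $\mathbb Q$. If $a>0$, its reduction is a nonzero invariant whose image under $\mathrm{HC}$ is $p^a\mathrm{Mi}^*(v)\equiv0$. This is impossible, so $a=0$.

For the symbol, note that the top degree part of $\mathrm{Mi}^*v_i$ is $P_i(f+u(t))=P_i(u(t))$. ∎

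We now show that (K2) identifies $A_R$ with $\Gamma(\mathrm{Bun}_R^\gamma,\mathcal D)$. This and part (a) can be checked after a finite étale extension of $R$. So assume that $C$ has a section $x$ with a formal coordinate.

The localization map of [BD] is defined over $R$. Namely, $\mathfrak g((t))$ acts on the moduli of bundles trivialized on the formal disc at $x$. Its Tate extension for the adjoint representation acts on the determinant line $\omega_{\mathrm{Bun}}$. Since $2$ is invertible, the critical extension maps to the operators twisted by half of this line. This gives a $G[[t]]$-equivariant filtered map from $\mathbb V$ to the pullback of $\mathcal D$, and we take invariants.

By Lemma 4, (K2) and §2.3, we obtain
$$A_R\subset\Gamma(\mathrm{Bun}^\gamma_R,\mathcal D)\subset A_K .$$
The induced map $A_k\to\Gamma(\mathrm{Bun}_k^\gamma,\mathcal D)$ is filtered, and on symbols it is the Hitchin pullback.

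Every global section of $\mathcal D_k$ on $\mathrm{Bun}^\gamma_k$ has finite order, because $\mathcal S_k$ is torsion-free. Its symbol lies in $\mathcal O(\mathbb B_k)$ by Proposition 3. So $A_k\to\Gamma(\mathrm{Bun}_k^\gamma,\mathcal D)$ is a filtered isomorphism. Its injectivity then forces $A_R=\Gamma(\mathrm{Bun}^\gamma_R,\mathcal D)$.

The isomorphism over $k$ is obtained by localizing $\Phi\bmod p$, so it does not depend on the lift of $C$. By (K2) it does not depend on $x$ or the coordinate.

Finally, over either field, a homogeneous $\mathcal O(\mathbb B)$-basis of $\mathcal S(U)$ lifts to an $A$-basis of $\mathcal D(U)$. This proves (a). It also gives $\operatorname{gr}\mathcal F_\xi=\mathcal S/\mathcal O(\mathbb B)_+\mathcal S$, which is the first assertion of (c). ∎

## 5. A parity theorem

In §§5–6 we work over $R$.

Let $\varphi$ be the full flag bundle of a $G$-torsor. For $\nu\in\rho+(\text{root lattice})$, let $\mathcal O\langle\nu\rangle$ be the line bundle associated with the character $\rho-\nu$ of the positive Borel subgroup. On a line of simple type $\alpha$ it has degree $\langle\nu,\alpha^\vee\rangle-1$.

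The next lemma follows Demazure's proof of Bott's theorem. It needs no restriction on $p$.

**Lemma 5.** *Suppose $\nu$ lies in the convex hull of $W\rho$. Then $R\varphi_*\mathcal O\langle\nu\rangle=\mathcal O[-\ell(w)]$ if $\nu=w\rho$, and $R\varphi_*\mathcal O\langle\nu\rangle=0$ otherwise.*

*Proof.* Induct first on the norm of $\nu$, and then on the number of positive coroots that are negative on $\nu$.

If $\langle\nu,\alpha^\vee\rangle=0$ for a simple $\alpha$, the direct image along the corresponding $\mathbb P^1$-fibration vanishes. If $\nu$ is strictly dominant, then $\nu=\rho$ and the assertion is $R\varphi_*\mathcal O=\mathcal O$.

Otherwise $\langle\nu,\alpha^\vee\rangle=-m<0$ for a simple $\alpha$. The direct image along that fibration lies in degree one. Its pullback to the flag bundle is filtered by the bundles $\mathcal O\langle\nu+j\alpha\rangle$ with $1\le j\le m$. Those with $j<m$ have smaller norm and contribute nothing. Hence $R\varphi_*\mathcal O\langle\nu\rangle=R\varphi_*\mathcal O\langle s_\alpha\nu\rangle[-1]$. ∎

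We also recall Kostant's observation. If $\sigma$ is a sum of $a$ distinct positive roots, then $\rho-\sigma$ lies in the convex hull of $W\rho$. If moreover $\rho-\sigma=w\rho$, then $a=\ell(w)$.

**Proposition 6.** *Put*
$$\mathcal W^{a,b}=R^bq_{2*}\bigl(\wedge^aT_1\otimes\omega_{q_2}\otimes\mathcal L\bigr).$$
*Then $\mathcal W^{a,b}=0$ when $a+b$ is odd. Every $\mathcal W^{a,b}$ is an iterated extension of pullbacks of bundles $\omega^j$ with $|j|\le e$.*

*Proof.* For minuscule $\lambda$, pull (4) back to the full flag bundle. Then apply Lemma 5 and Kostant's observation.

Let $\lambda$ be quasi-minuscule. The bundle $T_1$ is filtered by $\tau_2$, $\pi_1^*\mathfrak g_{-1}$ and $\pi_1^*\mathfrak g_{-2}$. On a fibre of $s$, the bundle $\mathfrak g_{-j}$ is a sum of copies of $\mathcal O(-j)$, because $\lambda$ acts on it with weight $-j$. So $\pi_1^*\mathfrak g_{-j}(j\Delta)$ is trivial on the fibres of $\pi_2$. Restricting to $\Delta$ gives
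$$\pi_1^*\mathfrak g_{-j}=\pi_2^*(\mathfrak g_{-j}\otimes\tau^j)(-j\Delta).$$
The torus weights of $\mathfrak g_{-j}\otimes\tau^j$ are exactly the roots of $\mathfrak g_j$.

By (5), the bundle in the proposition is therefore filtered by the bundles
$$\pi_2^*\Bigl(\wedge^{i_1}(\mathfrak g_{-1}\otimes\tau)\otimes\wedge^{i_2}(\mathfrak g_{-2}\otimes\tau^2)\otimes\tau^\epsilon\otimes\omega^e\Bigr)\bigl((l-1)\Delta\bigr),$$
where $\epsilon\in\{0,1\}$, $a=i_1+i_2+\epsilon$ and $l=e-i_1-2i_2$. Since $\mathcal O(\Delta)|_\Delta=\tau$, the complex $R\pi_{2*}\mathcal O((l-1)\Delta)$ is:

* filtered by $1,\tau,\dots,\tau^{l-1}$ in degree $0$, if $l>0$;
* zero, if $l=0$;
* filtered by $\tau^{l},\dots,\tau^{-1}$ in degree $1$, if $l<0$.

After applying $R\pi_{2*}$ and pulling back to the full flag bundle, we obtain line bundles
$$\mathcal O\langle\nu-n\theta\rangle\otimes\omega^{l-n}.$$
Here $\nu=\rho-\sigma$, with $\sigma$ a sum of $i_1+i_2$ distinct positive roots. We have $l=\langle\nu,\theta^\vee\rangle$, and $n$ lies between $0$ and $l$.

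Thus $\nu-n\theta$ lies on the segment from $\nu$ to $s_\theta\nu$, inside the convex hull of $W\rho$. By Lemma 5 it contributes only when $\nu=w\rho$ and $n\in\{0,l\}$. In that case $i_1+i_2=\ell(w)$, and the possibilities are:

| sign of $l$ | $n$ | $\epsilon$ | $a$ | $b$ |
|---|---|---|---|---|
| $+$ | $0$ | $0$ | $\ell(w)$ | $\ell(w)$ |
| $+$ | $l$ | $1$ | $\ell(w)+1$ | $\ell(s_\theta w)$ |
| $-$ | $0$ | $1$ | $\ell(w)+1$ | $\ell(w)+1$ |
| $-$ | $l$ | $0$ | $\ell(w)$ | $\ell(s_\theta w)+1$ |

A reflection has odd length, so $a+b$ is even in every row. For fixed $a$, all connecting maps therefore vanish. Each contribution is $\omega^l$ or $\mathcal O$, and $|l|=|\langle w\rho,\lambda\rangle|\le e$. ∎

## 6. The Hecke transform of $\mathcal D$ is locally free over $\mathcal D$

A *relative* module is a twisted $D$-module on $\mathrm{Bun}\times C$ in the $\mathrm{Bun}$ direction only. The next argument extends the associated graded computation of [BT, §3].

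**Proposition 7.** *As a relative module, $\widetilde H^i(\mathcal D)$ is an iterated extension of modules $\mathcal D\boxtimes\omega^j$ with $|j|\le e$. It vanishes for odd $i$.*

*Proof.* Filter the complex in (3) by $\Omega^j_{q_2}\otimes\mathcal L\otimes q_1^*\mathcal D_{\le m+j-d}$, for $m\ge0$. After the shift by $d$, its associated graded is
$$\omega_{q_2}\otimes\mathcal L\otimes\operatorname{Kos}(T_2;q_1^*\mathcal S),$$
where the Koszul complex has $\wedge^aT_2$ in cohomological degree $-a$.

Let $\mathcal S_{\mathcal H}$ be the algebra of functions on the classical cotangent stack of $\mathcal H$ relative to $C$. On a chart $U\to\mathcal H$, the linear equations given by $T_{U/\mathrm{Bun}\times C}/\mathfrak z$ form a regular sequence, for either projection, by the proof of Corollary 2. Take the equations from $T_{U/\mathcal H}/\mathfrak z$ first. It follows that $\operatorname{Kos}(T_i;\mathcal S_{\mathcal H})$ resolves $q_i^*\mathcal S$. Hence
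$$\operatorname{Kos}(T_2;q_1^*\mathcal S)\simeq\operatorname{Kos}(T_1\oplus T_2;\mathcal S_{\mathcal H})\simeq\operatorname{Kos}(T_1;q_2^*\mathcal S).$$

The projection formula now gives a spectral sequence with terms $\mathcal W^{a,b}\otimes\mathcal S(-a)$ in total degree $b-a$. Here $(-a)$ places the generator in degree $a$. By Proposition 6 all terms lie in even total degree. So this spectral sequence degenerates, and so does that of the order filtration.

Thus $N=\widetilde H^i(\mathcal D)$ has a filtration for which $\operatorname{gr}N$ is an iterated extension of the $\mathcal S$-modules $\mathcal W^{a,a+i}\otimes\mathcal S(-a)$, with smaller $a$ occurring as submodules. This filtration is compatible with the Gauss–Manin action and induces the indicated $\mathcal S$-action. That is the usual computation of a filtered direct image by the Spencer complex [La], applied on charts, and it involves no denominators.

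The lowest nonzero filtration step of $N$ is some $\mathcal W^{a,a+i}$. Its first line subbundle $\omega^j$ defines a map $\mathcal D\boxtimes\omega^j\to N$. This map is injective on associated graded modules, and its cokernel has a filtration of the same kind. Induction finishes the proof. ∎

**Proposition 8.** *On each $\mathrm{Bun}^\gamma\times C$ we have $\widetilde H^i(\mathcal D)\cong\mathcal D\boxtimes_A\widetilde M^i$. Here $\widetilde M^i$ is a vector bundle on $\mathrm{Op}_R\times_R C$ with a connection along $C$. As a bundle, it is an iterated extension of bundles $\omega^j$ with $|j|\le e$.*

*Proof.* Let $C'\subset C$ be an affine open meeting the special fibre. Put $\mathcal D'=\mathcal D\boxtimes\mathcal O_{C'}$ and $A'=A\otimes\mathcal O(C')$. By §4, $\Gamma(\mathcal D')=A'$ over $K$ and over $k$, and hence over $R$. In particular,
$$\Gamma(\mathcal D'_R)\to\Gamma(\mathcal D'_k)\quad\text{is surjective.}\tag{6}$$

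*Claim.* Let $N$ be an iterated extension of $n$ copies of $\mathcal D'$. Suppose $N_K\cong\mathcal D'_K\otimes_{A'_K}Q$ with $Q$ finite projective. Then $N\cong\mathcal D'^{\,n}$.

Write $0\to N'\to N\to\mathcal D'\to0$. Over $K$, the last map is induced by a map $Q\to A'_K$, which is surjective by faithful flatness. So the sequence splits over $K$, and $N'$ satisfies the same hypothesis. By induction $N'\cong\mathcal D'^{\,n-1}$.

Sections of $N_K$ have bounded denominators, although $\mathrm{Bun}^\gamma$ need not be quasi-compact. Indeed, $N_k$ is torsion-free by Proposition 3. So a section that is integral on one open set meeting the special fibre is integral everywhere.

Choose a lift $u\in\Gamma(N_K)$ of $1$ for which the exponent $a\ge0$ with $p^au\in\Gamma(N)$ is as small as possible. If $a>0$, the reduction of $p^au$ is a section of $N'_k$. By (6) it lifts to some $u'\in\Gamma(N')$. Then $u-p^{-a}u'$ is a lift of $1$ with smaller exponent. Hence $a=0$, the sequence splits, and the claim follows.

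By Proposition 7, (K3) and §2.4, the claim applies to $N=\widetilde H^i(\mathcal D)$ locally on $C$. Let $\widetilde M^i$ be the sheaf direct image of $N$ on $C$. It has an $A$-action, from $\Gamma(N)=\operatorname{Hom}_D(\mathcal D,N)$, and a commuting connection. The evaluation map $\mathcal D\boxtimes_A\widetilde M^i\to N$ is an isomorphism. The filtration of Proposition 7 splits locally on $C$, so it induces the required filtration of $\widetilde M^i$. ∎

The functors $H^i_\lambda$ are direct summands of the $\widetilde H^i$. For $i\ne0$, the module $H^i_\lambda(\mathcal D_R)$ is therefore $R$-flat with zero generic fibre, so it vanishes. For $i=0$ we get
$$H^0_\lambda(\mathcal D_R)=\mathcal D_R\boxtimes_AM,$$
where $M$ is a direct summand of $\widetilde M^0$. By (K3), $M_K\cong\mathcal V_{\lambda,K}$. It remains to identify the lattice $M$.

## 7. The eigenvalue

**Lemma 9.** *If $\lambda$ is minuscule, every nonzero connection-stable subsheaf of $\mathcal V_{\lambda,k}$ on $\mathrm{Op}_k\times C$ has full rank.*

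*Proof.* Put $F=k(C)$. Filter $V_\lambda\otimes F[\mathbb B]$ by the sum of the polynomial degree and the depth below the highest weight. By (1), the connection raises degree by one, with symbol $\phi=f+\sum b_is_i$. The associated graded of a stable submodule is $\phi$-stable and has the same rank. So it suffices to show that the characteristic polynomial of $\phi$ is irreducible over $F(\mathbb B)$.

This polynomial is the pullback of $\prod_{\mu\in W\lambda}(y-\mu)$ along the surjective linear map $\mathbb B_F\to\mathfrak c_F$. The weights $\mu$ are distinct modulo $p$, because their differences pair with the roots of $G$ to integers in $[-2,2]$. They form one orbit of the Galois group $W$ of $\check{\mathfrak t}\to\mathfrak c$. So the polynomial is irreducible over $F(\mathfrak c)$. It remains irreducible over the purely transcendental extension $F(\mathbb B)$. ∎

For quasi-minuscule $\lambda$ this statement is false: the kernel of the $p$-curvature is a proper stable subbundle. The following lemma replaces it.

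**Lemma 10.** *Let $\lambda$ be quasi-minuscule and $p>h$. Let $\xi$ be a geometric generic point of $\mathrm{Op}_k$. Let $\mathcal V$ be $\mathcal V_{\lambda,\xi}$ or its dual, with $p$-curvature $\psi$. Then:*

1. *A connection-stable subsheaf of $\mathcal V$ either lies in $\ker\psi$ or generically contains $\operatorname{im}\psi$.*
2. *$\operatorname{Hom}_{\mathcal O}(\omega^j,\ker\psi)=0$ for $j>-p$.*

*Proof.* Since $p>h$, we have $p\nmid|W|$. The invariants of the $p$-curvature define a map $\mathrm{Op}_k\to\mathbb B^{(1)}$. It is finite and faithfully flat by the theorem of Bezrukavnikov–Chen–Zhu [BT, Appendix]. So $\xi$ maps to a geometric generic point of $\mathbb B^{(1)}$.

By Steps 1 and 2 of Proposition 3, the corresponding cameral cover of $C^{(1)}$ is smooth and connected. Write it as the Frobenius twist of a $W$-cover $\pi:\widetilde C\to C$.

At the generic point of $\widetilde C$, the $\check G$-bundle has a tautological $\check T$-reduction in which the $p$-curvature lies in $\check{\mathfrak t}^{\rm reg}$. The $p$-curvature is horizontal, so the connection preserves this reduction.

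The nonzero weights of the representation are the short roots of a simple factor. They have multiplicity one and form one $W$-orbit. They are nonzero and distinct modulo $p$, because $p$ is odd and very good and short roots are shortest vectors of the root lattice. By genericity, the corresponding eigenvalues of $\psi$ are nonzero and distinct. A stable subsheaf is $\psi$-stable, and its pullback is Galois invariant. This proves (1).

Let $V_0$ be the zero weight space. Extend the induced $\check B$-reduction over $\widetilde C$. The sheaf $\pi^*\ker\psi$ lies in the subbundle of weights of height $\ge0$. Projection to height zero gives a horizontal, $W$-equivariant injection
$$\pi^*\ker\psi\hookrightarrow V_0\otimes\mathcal O_{\widetilde C}.$$
By Cartier descent, $\ker\psi=\mathrm{Fr}^*N'$ for a bundle $N'$ on $C^{(1)}$. Taking horizontal sections gives
$$N'\hookrightarrow\bigl(V_0\otimes\pi^{(1)}_*\mathcal O_{\widetilde C^{(1)}}\bigr)^W=\bigoplus_i\omega_{C^{(1)}}^{-m_i},$$
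where the $m_i$ are the degrees of free generators of $(V_0\otimes k[\check{\mathfrak t}])^W$ over $k[\mathfrak c]$.

We have $V_0^W=0$. Since $p\nmid|W|$, it suffices to check this in characteristic zero. There, for each root $SL_2$, a zero weight vector lies in a sum of trivial and adjoint representations. The reflection negates its adjoint component. So a $W$-invariant zero weight vector is killed by all root vectors, and is zero.

Hence all $m_i\ge1$. Therefore $\ker\psi\subset\bigoplus\omega^{-pm_i}$, which proves (2). ∎

### Proof of parts (b) and (c)

Fix a component of $\mathrm{Bun}$. Multiply the isomorphism $M_K\cong\mathcal V_{\lambda,K}$ by a power of $p$ so that it becomes a map $u:M\to\mathcal V_{\lambda,R}$ with nonzero reduction $\bar u$. Let $a\ge0$ be minimal such that $u'=p^au^{-1}$ is integral.

Suppose $a>0$. Then $\bar u$ and $\bar u'$ are nonzero horizontal maps with $\bar u'\bar u=0$. For minuscule $\lambda$ this contradicts Lemma 9.

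For quasi-minuscule $\lambda$, restrict to the geometric generic oper $\xi$. Both $M_\xi$ and its dual are direct summands of iterated extensions of bundles $\omega^j$ with $|j|\le e\le h-1<p$. By Lemma 10(2), the image of $\bar u$ is not contained in $\ker\psi$. By Lemma 10(1), it generically contains $\operatorname{im}\psi$. Hence $\bar u'\psi=0$. The transpose of $\bar u'$ is then a nonzero map from $M_\xi^*$ to the kernel of the $p$-curvature of $\mathcal V_{\lambda,\xi}^*$. This contradicts Lemma 10(2).

So $a=0$, the map $u$ is an isomorphism, and
$$H^0_\lambda(\mathcal D_R)\cong\mathcal D_R\boxtimes_{A_R}\mathcal V_{\lambda,R}.$$
Over $K$ this is a scalar multiple of the isomorphism (K3). Both sides are $R$-flat, so it is $A_R$-linear for the action induced on the left by functoriality.

The module $\mathcal D_R$ and all the $\widetilde H^i(\mathcal D_R)$ are $R$-flat. So the functors $\widetilde H^i$ and their natural summands $H^i_\lambda$ commute with reduction modulo $p$ on $\mathcal D_R$. This proves (b).

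Likewise, $\mathcal D_k$ and all the $\widetilde H^i(\mathcal D_k)$ are flat over $A_k$. Applying the Koszul resolution of $k_\xi$ gives
$$H^i_\lambda(\mathcal F_\xi)=H^i_\lambda(\mathcal D_k)\otimes_{A_k}k_\xi .$$
Together with §4, this proves (c). ∎
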